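\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\fa}{\mathfrak a}
\newcommand{\bv}{\mathbf v}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

\title{Ergodic actions of $MA$ and horospherical invariant measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

This paper is concerned with Radon measures on $\Gamma\backslash G$ which are invariant under a maximal horospherical subgroup $N$. Here $G\neq\{1\}$ is the identity component of a semisimple real algebraic group, $G$ has no compact factors, $G=KAN$ is an Iwasawa decomposition, and $\Gamma$ is a discrete subgroup. Let $M$ be the centralizer of $A$ in $K$ and $\fa$ the Lie algebra of $A$. We put $L=MA$ and $\F=G/LN=K/M$, and we write $\sigma:G\times\F\to\fa$ for the Iwasawa cocycle.

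Given $\psi\in\fa^*$, a finite measure $\nu\neq0$ on $\F$ is \emph{$\psi$-conformal} for $\Gamma$ if
\begin{equation*}
\nu(\gamma E)=\int_E e^{-\psi(\sigma(\gamma,\xi))}\,d\nu(\xi)
\end{equation*}
for all $\gamma\in\Gamma$ and all Borel sets $E$. If $\tilde\nu$ is the right $M$-invariant lift of $\nu$ to $K$, then
\begin{equation}\label{eq:BR}
dm_\nu(k\exp(v)n)=e^{\psi(v)}\,d\tilde\nu(k)\,dv\,dn
\end{equation}
descends to an $N$-invariant Radon measure on $\Gamma\backslash G$. Right translation by an element of $L$ multiplies $m_\nu$ by a constant.

If $m$ is any ergodic $N$-invariant Radon measure, each right translate $m\cdot l$, with $l\in L$, is either proportional or singular to $m$. The \emph{quasi-invariance group}
\begin{equation*}
H_m=\{l\in L: m\cdot l\ \text{is proportional to}\ m\}
\end{equation*}
is closed in $L$. The classification of invariant measures turns on two questions. Which subgroups can $H_m$ be? When $\nu$ is ergodic, which actions of $L$ can appear on the space of $N$-ergodic components of $m_\nu$? Our purpose is to answer both.

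The classification theorems which extend Furstenberg's theorem \cite{Fu} to infinite volume say that $H_m$ contains $A$, unless $m$ is carried by degenerate orbits such as closed horospheres. This is the case for geometrically finite groups \cite{Bu,Ro}, for regular covers of surfaces of finite area \cite{LS}, for weakly tame surfaces \cite{Sa1}, and for regular covers of geometrically finite hyperbolic manifolds \cite{LL}. There are similar results for Anosov and related groups in higher rank \cite{LLLO,CK}. On the surfaces just mentioned, the non-degenerate ergodic measures correspond to minimal positive eigenfunctions of the Laplacian, by a construction of Babillot \cite{Ba}. On an arbitrary surface, the volume is ergodic for the horocycle flow as soon as Lebesgue measure on the circle is ergodic for $\Gamma$ \cite{Ka}. For the problem of going beyond tame surfaces, see \cite[\S1.4]{Sa2}.

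Let $v_0\in\fa$ be the vector on which every simple root takes the value $1$. In \S\S2--4 we show that every lattice has a subgroup on which all ergodic actions of $L$ occur at once.

\begin{thm}\label{thm:A}
Let $\Gamma_0$ be a lattice in $G$, and let $\psi\in\fa^*$ satisfy $\psi(v_0)>0$. There is a free Zariski dense subgroup $\Gamma$ of $\Gamma_0$ with the following property. For every ergodic nonsingular action of $L$ on a standard probability space $Z$, there is a $\Gamma$-ergodic $\psi$-conformal measure $\nu$ such that
\begin{itemize}
\item[(i)] $L^\infty(\Gamma\backslash G,m_\nu)^N$ is $L$-equivariantly isomorphic to $L^\infty(Z)$;
\item[(ii)] $m_\nu$-almost every $N$-orbit is dense in $\Gamma\backslash G$.
\end{itemize}
\end{thm}

In \S5 we deduce the answer to the first question.

\begin{thm}\label{thm:B}
Let $\Gamma$ be as in Theorem {\rm\ref{thm:A}}. For every closed subgroup $H$ of $L$, there is an ergodic $N$-invariant Radon measure $m$ on $\Gamma\backslash G$ such that $H_m=H$ and $m$-almost every $N$-orbit is dense in $\Gamma\backslash G$.
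\end{thm}

The closest earlier result is due to Dal'Bo, Farre, Landesberg and Minsky \cite{DFLM}. They found the first ergodic Radon measure for a horocycle flow which is neither carried by a closed orbit nor quasi-invariant under the geodesic flow. It has $H_m=\{1\}$, and it lives on a surface of the second kind. Its support is a proper minimal set which is disjoint from all its geodesic translates, so the failure of quasi-invariance is already visible topologically. As far as we know, no ergodic Radon measure with dense orbits and $A\not\subset H_m$ was known, in any rank. For $G=\operatorname{PSL}_2(\R)$ our results read as follows.

\begin{cor}\label{cor:C}
Let $\delta\geqslant\frac12$. Every orientable hyperbolic surface of finite area has a cover $\Sigma$ of the first kind with the following properties.
\begin{itemize}
\item[(i)] For every $\tau\geqslant0$, the horocycle flow on $T^1\Sigma$ has an ergodic invariant Radon measure of full support which is quasi-invariant under the time $t$ map of the geodesic flow exactly when $t\in\tau\Z$.
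\item[(ii)] Every ergodic nonsingular flow is induced by the geodesic flow on the ergodic components of Babillot's measure for some minimal positive eigenfunction on $\Sigma$ with eigenvalue $\delta(\delta-1)$.
\end{itemize}
\end{cor}

The proof has three steps. We encode all ergodic actions of $L$ in one Bratteli diagram with edges labelled by $L$. We then replace each edge by an element of $\Gamma_0$ whose $L$-component is close to its label, up to a factor depending only on the level. The errors are summable, and so they do not affect the ergodic decomposition. Finally we add generators until the action on $\F$ becomes minimal.

Several ingredients are borrowed. The description of cocycles by edge labels is classical; see \cite{Re}. Stability under summable errors goes back to Kakutani and to Araki and Woods \cite{AW}. Boca and Zaharescu \cite[\S\S3--4]{BZ} combined it with a choice of multiplicities in order to replace prescribed eigenvalue lists by lists built from primes, and we use both devices for labels in $L$. Lattice elements are produced by mixing, as in \cite{Ma}, and the ping-pong estimates are of the kind found in \cite{Be}. Free subgroups are enlarged one generator at a time in \cite{MS}, and full limit sets in higher rank are obtained in this way in \cite{DH}. Long, nearly parallel edges play here the role of the crossings in \cite{DFLM}.

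\medskip
\noindent{\bf Notation.} The lattice $\Gamma_0$ and the form $\psi$ are fixed throughout.
\begin{itemize}
\item[] $a_t=\exp(tv_0)$, and $\chi:L\to(0,\infty)$ is the surjective character $\chi(m\exp v)=e^{\psi(v)}$;
\item[] $d$ is a proper bi-invariant metric on $L=M\times A$;
\item[] $\bv:G/N\to\fa$ is defined by $g\in K\exp(\bv(gN))N$, so that $\sigma(g,\xi)=\bv(gz)-\bv(z)$ for every $z\in G/N$ lying over $\xi$;
\item[] $\hat m_\nu$ is the $\Gamma$-invariant measure $e^{\psi(v)}d\tilde\nu(k)\,dv$ on $G/N$, a space on which $L$ acts on the right;
\item[] $w_0\in K$ represents the longest element of the Weyl group, $N^-=w_0Nw_0^{-1}$, $o$ is the base point of $\F$, and $o^-=w_0o$;
\item[] two points (flags) of $\F$ are \emph{opposite} if they form a pair in $G(o,o^-)$, and two sets are opposite if each flag of one is opposite to each flag of the other;
\item[] $[g]\in L$ is the middle component of an element $g$ of the open set $N^-LN$;
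\item[] $\F$ carries a $K$-invariant Riemannian metric, and $\mathcal H^1$ is one-dimensional Hausdorff measure;
\item[] $\|\mu\|$ is the total mass of a measure $\mu$.
\end{itemize}

\section{A universal labelled diagram}

A \emph{labelled diagram} consists of finite sets $V_n$ of vertices, $n\geqslant0$, finite sets $E_n$ of edges from $V_{n-1}$ to $V_n$, and a label $c_e\in L$ for each edge $e$. The set $V_0$ has one element, the root. Every vertex emits an edge, and every vertex except the root receives one.

For a path $p=e_1\cdots e_n$ we put $c_p=c_{e_1}\cdots c_{e_n}$. Let $X_w$ be the compact space of infinite paths starting at $w$, and let $X$ be this space for the root. Two elements of $X$ are \emph{tail equivalent} if they have the form $x=py$ and $x'=p'y$. We then set
\begin{equation*}
\kappa(x',x)=c_{p'}c_p^{-1},\qquad (x,l)\sim(x',\kappa(x',x)l)\quad\text{for $l\in L$}.
\end{equation*}

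If $\mu$ is nonsingular for tail equivalence, the right action of $L$ on the $\sim$-invariant elements of $L^\infty(X\times L,\mu\times\text{Haar})$ is called the \emph{Mackey range}. The same definition applies to any cocycle on a countable nonsingular equivalence relation. The Mackey range does not change if we pass to a cohomologous cocycle, or restrict to a set meeting almost every class.

\begin{defn}
A probability measure $\mu$ on $X$ is \emph{balanced} if, for every vertex $w$ and every Borel set $S\subset X_w$, the number
\begin{equation}\label{eq:muw}
\mu_w(S)=\chi(c_p)\mu(pS)
\end{equation}
is the same for all paths $p$ from the root to $w$. It is \emph{spreading} if, for $\mu$-almost every $x$, the closure of the $\sim$-class of $(x,1)$ contains $\{x\}\times L$.
\end{defn}

In the next lemma the sets $V_n$ and $E_n$ may be countably infinite.

\begin{lem}\label{lem:perturb}
Let $X'\subset X$ be a Borel union of tail classes. Let $f_n,f'_n$ be Borel maps from $X'$ to a group with a complete bi-invariant metric $d$, depending only on $(x_n,x_{n+1},\ldots)$. Suppose that $\sum_n d(f_n(x),f'_n(x))<\infty$ for all $x\in X'$. Then the limits
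\begin{equation*}
b_n=\lim_k\,(f_{n+1}\cdots f_k)(f'_{n+1}\cdots f'_k)^{-1}
\end{equation*}
exist, depend only on $(x_{n+1},x_{n+2},\ldots)$, and satisfy
\begin{equation}\label{eq:b}
b_{n-1}=f_nb_n(f'_n)^{-1},\qquad d(b_n,1)\leqslant\sum_{k>n}d(f_k,f'_k).
\end{equation}
For $x,x'$ agreeing beyond level $n$, put
\begin{equation*}
\kappa_f(x',x)=(f_1\cdots f_n)(x')\,\big((f_1\cdots f_n)(x)\big)^{-1}.
\end{equation*}
Then $\kappa_f(x',x)=b_0(x')\kappa_{f'}(x',x)b_0(x)^{-1}$.
\end{lem}

\begin{proof}
By bi-invariance, the terms of index $k-1$ and $k$ in the sequence defining $b_n$ are at distance $d(f_k,f'_k)$. This gives the convergence and \eqref{eq:b}. Iterating \eqref{eq:b} yields $f_1\cdots f_n=b_0f'_1\cdots f'_nb_n^{-1}$, and the last assertion follows because $b_n(x)=b_n(x')$.
\end{proof}

We use the following theorem of Golodets and Sinel'shchikov \cite{GS} and of Adams, Elliott and Giordano \cite{AEG}: \emph{every ergodic nonsingular action of an amenable second countable locally compact group is the Mackey range of a Borel cocycle on an ergodic nonsingular hyperfinite equivalence relation.} It applies to $L$. Fix a countable dense set $L_0\subset L$ containing $1$.

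\begin{prop}\label{prop:model}
Every ergodic nonsingular action of $L$ is the Mackey range of a balanced spreading measure on a diagram with labels in $L_0$.
\end{prop}

\begin{proof}
Realize the action by a cocycle $\kappa_0$ on an ergodic hyperfinite relation $R$ on a standard probability space $(B_0,\mu)$. Write $R$ as an increasing union of finite Borel equivalence relations $R_n$, where $R_0$ is equality. Let $\hat\kappa$ be the cocycle with values in $L\times\R$ whose components are $\kappa_0$ and the logarithm of the Radon--Nikodym cocycle $d\mu(x')/d\mu(x)$. After removing an invariant null set, the cocycle identity holds everywhere.

\emph{Step 1: coding.} Choose decreasing Borel transversals $B_n$ for $R_n$, and let $\pi_nx\in B_n$ be the representative of $x$. Put $f_n(x)=\hat\kappa(\pi_{n-1}x,\pi_nx)$. Fix a sequence of Borel sets $(T_n)$ separating the points of $B_0$.

Starting from $V_0=\{B_0\}$, we construct countable Borel partitions $E_n$ of $B_{n-1}$ and $V_n$ of $B_n$. The partition $E_n$ will refine $V_{n-1}$, and $\pi_n$ will map each atom of $E_n$ bijectively onto an atom of $V_n$. This defines a diagram, in which each vertex will receive finitely many edges. A path $p$ from the root to $w\in V_n$ then determines a Borel section $\iota_p:w\to B_0$ of $\pi_n$.

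Given $V_{n-1}$, choose a countable Borel partition $\mathcal P$ refining it, such that on each atom:
\begin{itemize}
\item[--] $\pi_n$ is injective;
\item[--] the oscillation of $f_n$ is at most $2^{-n}$;
\item[--] $1_{T_n}\circ\iota_p$ is constant for each of the finitely many relevant paths $p$ of length $n-1$.
\end{itemize}
Let $V_n$ be the partition of $B_n$ according to the finite set of atoms of $\mathcal P$ which meet $\pi_n^{-1}(b)$, and let $E_n=\mathcal P\vee\pi_n^{-1}V_n$. These have the required properties.

Send $x\in B_0$ to the path whose $n$th edge contains $\pi_{n-1}x$. This Borel map is injective, by the choice of $(T_n)$. Replacing $x$ by $\iota_p(\pi_nx)$ replaces its first $n$ edges by $p$ and keeps the others. Hence the image is a union of tail classes, $R_n$ becomes agreement beyond level $n$, and $\hat\kappa=\kappa_f$.

For $e\in E_n$, let $(c_e,\log\theta_e)$ be a value of $f_n$ on $e$. By Lemma \ref{lem:perturb}, $\hat\kappa$ is cohomologous, through a bounded function, to the cocycle defined by these labels. After multiplying $\mu$ by a density bounded above and below, its Radon--Nikodym cocycle at $(p'y,py)$ is therefore $\theta_{p'}/\theta_p$, where $\theta_p$ is the product of the $\theta_e$ along $p$.

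Choose finite subsets of the $V_n$ so large that the paths staying in them have positive measure. Restrict to these paths, normalize $\mu$, and discard the vertices and edges visited with probability $0$. The diagram now has finite levels. By ergodicity, the Mackey range is unchanged.

\emph{Step 2: multiplicities.} Let $F_n\subset L$ be a finite set which is $1/n$-dense in the ball of radius $n$ about $1$. We replace each $e\in E_n$ by parallel copies $e'$ of three kinds: one copy labelled $fc_e$ for each $f\in F_n$, a number of \emph{ordinary} copies labelled $c_e$, and one last copy. If $C_n$ is large, we can choose the number of ordinary copies and the last label so that, for every $e\in E_n$,
\begin{equation*}
\sum_{e'}\chi(c_{e'})^{-1}=C_n\theta_e,
\end{equation*}
with the last copy contributing at most $\chi(c_e)^{-1}$. We take $C_n$ so large that the copies which are not ordinary contribute at most $2^{-n}C_n\theta_e$.

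Lift $\mu$ to the new path space as follows. Given $x$, choose the copy $e'$ of $x_n$ with probability $\chi(c_{e'})^{-1}/(C_n\theta_{x_n})$, independently for each $n$. The Radon--Nikodym cocycle of the lift is $\chi(c_p)/\chi(c_{p'})$, so the lift is balanced.

Suppose for a moment that every copy of $e$ is given the label $c_e$. An invariant function is then unaffected by finitely many changes of copies. By Kolmogorov's zero-one law it does not depend on the copies, so the Mackey range is the old one. By the Borel--Cantelli lemma, almost every path eventually uses only ordinary copies. Hence Lemma \ref{lem:perturb} shows that the true labels give the same Mackey range.

If $x_n$ is ordinary and $p=x_1\cdots x_{n-1}$, then changing only the $n$th edge gives
\begin{equation*}
(x,1)\sim(x',c_pfc_p^{-1}),\quad\text{for $f\in F_n$}.
\end{equation*}
The set $c_pF_nc_p^{-1}$ is again $1/n$-dense in the ball of radius $n$, and $x'\to x$ as $n\to\infty$. Thus the lift is spreading.

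\emph{Step 3: labels in $L_0$.} Move each label of level $n$ by at most $2^{-n}$, into $L_0$. By Lemma \ref{lem:perturb} there is a continuous map $b:X\to L$ such that the homeomorphism $(x,l)\mapsto(x,b(x)l)$ carries the old relation $\sim$ to the new one. The normalization of $\chi(b)^{-1}\mu$ is balanced and spreading for the new labels, and it has the same Mackey range.
\end{proof}

\begin{thm}\label{thm:universal}
There is one labelled diagram on which every ergodic nonsingular action of $L$ is the Mackey range of a balanced spreading measure.
\end{thm}

\begin{proof}
By a \emph{floor} we mean a finite set of edges from $\{1,\ldots,i\}$ to $\{1,\ldots,j\}$, labelled in $L_0$, with no isolated vertex. It is \emph{trivial} if $i=j$ and it has exactly one edge $k\to k$, labelled $1$, for each $k$. Enumerate the floors as $\Phi_1,\Phi_2,\ldots$.

Call a sequence of composable floors, starting from a single vertex, \emph{slow} if its $n$th term is trivial or is one of $\Phi_1,\ldots,\Phi_n$. There are finitely many slow sequences of each finite length. Any diagram with labels in $L_0$ becomes slow after inserting trivial floors, and this changes neither its path space nor the relation $\sim$.

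Take as vertices of level $n$ the pairs $(\omega,k)$, where $\omega$ is a slow sequence of length $n$ and $k$ is a terminal vertex of $\omega$. If $\omega'$ is $\omega$ with its last floor removed, the edges from $(\omega',i)$ to $(\omega,k)$ are the edges $i\to k$ of that floor. The path space of each infinite slow sequence is a closed union of tail classes in this diagram. The measures from Proposition \ref{prop:model}, extended by zero, therefore remain balanced and spreading and keep their Mackey ranges.
\end{proof}

\section{Diagrams and subgroups of a lattice}

Put $J(g,\xi)=e^{-\psi(\sigma(g,\xi))}$. For a non-empty compact set $Y\subset\F$ and a measure $\nu$ on $\F$, define
\begin{equation*}
|g|_Y=\max\Big(\Lip(g|_Y),\ \max_{\xi\in Y}J(g,\xi)\Big),\qquad g\star\nu=g_*\big(J(g,\cdot)\nu\big).
\end{equation*}
The operation $\star$ is an action of $G$, and the $\psi$-conformal measures for $\Gamma$ are the non-zero finite measures fixed by $\Gamma$. We have $|gg'|_Y\leqslant|g|_{Y'}|g'|_Y$ if $g'Y\subset Y'$, and $\|g\star\nu\|\leqslant|g|_Y\|\nu\|$ if $\nu$ is carried by $Y$.

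Recall that being opposite is a symmetric open condition, and that opposite flags are distinct. The flags opposite to $o^-$ form the dense open cell $N^-o$. For $v$ in the closed positive chamber, let $r(v)$ be the maximum of $e^{-\alpha(v)}$ over the simple roots $\alpha$.

\begin{lem}\label{lem:cartan}
Let $Y\subset N^-o$ be compact. There is $C>0$ such that, for all $v$ in the closed positive chamber and all $\xi\in Y$,
\begin{equation*}
\|\sigma(\exp v,\xi)-v\|\leqslant C,\qquad
\Lip(\exp v|_{Y\cup\{o\}})\leqslant Cr(v),\qquad
\|D_\xi(\exp v)\|\geqslant r(v)/C.
\end{equation*}
\end{lem}

\begin{proof}
In exponential coordinates on $N^-o$, the element $\exp v$ acts linearly with norm $r(v)\leqslant1$. It thus preserves a closed ball containing $Y$, on which the coordinates are bi-Lipschitz. This gives the last two estimates. If $\xi=uo$ with $u\in N^-$, and $u'=\exp(v)u\exp(-v)$, then
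\begin{equation*}
\sigma(\exp v,\xi)=v+\bv(u'N)-\bv(uN).
\end{equation*}
Both $u$ and $u'$ stay in a compact set, which gives the first estimate.
\end{proof}

\begin{lem}\label{lem:lattice}
Let $\lambda,\rho\in G$, and put $\xi^+=\lambda o$ and $\xi^-=\rho^{-1}o^-$. For all large $t$ there are elements $g_t=\lambda_ta_t\rho_t\in\Gamma_0$ with $\lambda_t\to\lambda$ and $\rho_t\to\rho$. For a compact set $Y\subset\F$, the following hold as $t\to\infty$.
\begin{itemize}
\item[(i)] If $Y$ is opposite to $\xi^\mp$, then $g_t^{\pm1}Y\to\xi^\pm$ and $|g_t^{\pm1}|_Y\to0$.
\item[(ii)] If $\lambda\in N^-$ and $Y\subset N^-o$ is opposite to $\xi^-$, then $a_t^{-1}[g_tu]\to[\rho u]$, uniformly for $u\in N^-$ with $uo\in Y$.
\end{itemize}
\end{lem}

\begin{proof}
The group $(a_t)$ is unbounded in every simple factor, so it acts on $\Gamma_0\backslash G$ as a mixing flow \cite{HM}. If $U$ and $U'$ are neighbourhoods of $\lambda$ and $\rho$, then $\Gamma_0Ua_t$ meets $\Gamma_0(U')^{-1}$ for all large $t$. This says that $Ua_tU'$ meets $\Gamma_0$, and it gives the elements $g_t$.

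If $Y$ is opposite to $\xi^-$, then $\rho_tY$ eventually stays in a compact subset of $N^-o$. Since $r(tv_0)=e^{-t}$ and $\psi(v_0)>0$, Lemma \ref{lem:cartan} proves (i) for $g_t$. We have $w_0v_0=-v_0$, because $-w_0$ permutes the simple roots. Hence $g_t^{-1}=(\rho_t^{-1}w_0)a_t(w_0^{-1}\lambda_t^{-1})$, and the same argument applies to $g_t^{-1}$.

For (ii), write $\rho_tu\in u_t[\rho_tu]N$, where $u_t\in N^-$ is bounded. Since $L$ normalizes $N$,
\begin{equation*}
[g_tu]=[\lambda_ta_tu_ta_t^{-1}]\,a_t\,[\rho_tu].
\end{equation*}
The first factor tends to $[\lambda]=1$, and $a_t$ is central in $L$.
\end{proof}

\begin{defn}
Let $\Gamma$ be a free subgroup of $\Gamma_0$, and let $\Lambda\subset\F$ be a non-empty compact $\Gamma$-invariant set with $\mathcal H^1(\Lambda)=0$. The pair $(\Gamma,\Lambda)$ is \emph{sparse} if there is a closed ball $B$ of positive radius such that
\begin{itemize}
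\item[(S1)] $\gamma B$ is opposite to $B$ for all $\gamma\in\Gamma\setminus\{1\}$;
\item[(S2)] $\sum_{\gamma\in\Gamma}|\gamma|_B<\infty$;
\item[(S3)] $\max_{\xi\in B}\dist(\gamma\xi,\Lambda)\to0$ as $\gamma$ leaves finite subsets of $\Gamma$.
\end{itemize}
\end{defn}

\begin{prop}\label{prop:embed}
For every labelled diagram there is a sparse pair $(\Gamma_1,\Lambda_1)$ with the following property. Each balanced measure $\mu$ gives a $\psi$-conformal measure $\nu_1$ for $\Gamma_1$, carried by $\Lambda_1$, such that the action of $L$ on $L^\infty(G/N,\hat m_{\nu_1})^{\Gamma_1}$ is the Mackey range of $\mu$. If $\mu$ is spreading, then $\overline{\Gamma_1z}\supset zL$ for $\hat m_{\nu_1}$-almost every $z$.
\end{prop}

\begin{proof}
\emph{Step 1: the generators.} Choose $\eta_e\in N$ for each edge $e$, so that the flags $\xi_e^-=\eta_e^{-1}o^-$ of distinct edges entering the same vertex are opposite. All these flags are opposite to $o$.

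For $w\in V_n$, choose an open neighbourhood $U_w$ of $o$, inside a fixed compact subset of $N^-o$. We take it so small that, for every $e$ entering $w$, it is opposite to $\xi_e^-$ and
\begin{equation*}
d([\eta_eu],1)<2^{-n},\quad\text{for $u\in N^-$ with $uo\in U_w$}.
\end{equation*}
For the edges $e$ leaving $w$, choose pairwise opposite flags $\xi_e^+=u_eo\in U_w$, with $u_e\in N^-$.

By a \emph{letter} we mean an edge $e$ or a reversed edge $\bar e$, and we set $\bar{\bar e}=e$. If $e$ leaves $w$, choose small closed balls $D_e\subset U_w$ about $\xi_e^+$ and $D_{\bar e}$ about $\xi_e^-$. We say that $D_h$ is attached to the initial vertex of the letter $h$. We attach one more ball $B$ to the root. All this can be done so that distinct balls attached to the same vertex are opposite. Let $Y_h$ be the union of the balls other than $D_{\bar h}$ which are attached to the terminal vertex of $h$.

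We now choose $t_1,t_2,\ldots$ in succession. Put
\begin{equation*}
W_n=\chi(a_{t_1+\cdots+t_n})\max_p\chi(c_p),\qquad
\varepsilon_n=2^{-n-2}|E_n|^{-1}\min(1,W_{n-1}^{-1}),
\end{equation*}
where $p$ runs over the paths of length $n$ from the root, and $W_0=1$. Note that $\varepsilon_n$ is known before $t_n$ is chosen. For $e\in E_n$, apply Lemma \ref{lem:lattice} with $\lambda=u_e$ and $\rho=c_e\eta_e$. If $t_n$ is large, we obtain $g_e\in\Gamma_0$ such that, with $g_{\bar e}=g_e^{-1}$,
\begin{gather}
g_hY_h\subset D_h,\qquad |g_h|_{Y_h}\leqslant\varepsilon_n,\quad\text{for $h\in\{e,\bar e\}$},\label{eq:pp}\\
d([g_eu],a_{t_n}c_e)\leqslant2^{1-n},\quad\text{if $u\in N^-$ and $uo\in D_{e'}$ for an edge $e'$ following $e$}.\label{eq:approx}
\end{gather}
In particular,
\begin{equation}\label{eq:half}
\sum_h|g_h|_{Y_h}\leqslant\tfrac12 .
\end{equation}

\emph{Step 2: the pair.} A \emph{word} is a path made of letters. It is \emph{reduced} if no $h$ is followed by $\bar h$, and we write $\langle q\rangle$ for the reduction of $q$. For $q=h_1\cdots h_k$, put $g_q=g_{h_1}\cdots g_{h_k}$. If $q$ is reduced, then $g_qY_{h_k}\subset D_{h_1}$. By \eqref{eq:half}, the sum of $|g_q|_{Y_{h_k}}$ over all reduced words of length $k$ is at most $2^{-k}$.

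For an infinite reduced word $\omega=h_1h_2\cdots$, the compact sets $g_{h_1\cdots h_k}Y_{h_k}$ therefore decrease to a point $\xi(\omega)\in D_{h_1}$. The map $\xi$ is continuous and satisfies
\begin{equation*}
g_q\xi(\omega)=\xi(\langle q\omega\rangle).
\end{equation*}
It is injective on the words starting at a given vertex, since the balls attached to one vertex are disjoint.

Let $\Gamma_1$ consist of the $g_q$ with $q$ a closed word at the root. Let $\Lambda_1$ consist of the $\xi(\omega)$ with $\omega$ starting at the root. Then $\Lambda_1$ is compact and invariant. It is covered by sets of total diameter at most $2^{-k}\diam\F$ for every $k$, so $\mathcal H^1(\Lambda_1)=0$.

If $q=h_1\cdots h_k$ is closed, reduced and non-empty, then $g_qB\subset D_{h_1}$. Thus (S1) holds, and $\Gamma_1$ is isomorphic to the fundamental group of the diagram, which is free. Condition (S2) follows from \eqref{eq:half}. The last unreversed letter of $q$ has index at least $k/2$, and the initial segment ending there can be prolonged to an infinite reduced word. Hence $g_qB$ lies within $2^{-k/2}\diam\F$ of $\Lambda_1$. There are finitely many $q$ of each length, so (S3) holds.

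\emph{Step 3: removing the errors.} For $y\in X_w$, define $u(y)\in N^-$ by $\xi(y)=u(y)o$. On $X$, set
\begin{equation*}
f_n(x)=a_{t_n}c_{x_n},\qquad f'_n(x)=[g_{x_n}u(x_{n+1}x_{n+2}\cdots)].
\end{equation*}
By \eqref{eq:approx}, Lemma \ref{lem:perturb} applies, with uniform convergence. If $w\in V_n$, we regard $b_n$ as a function on $X_w$, and we put
\begin{equation*}
s(y)=u(y)b_n(y)^{-1}N\in G/N,\quad\text{for $y\in X_w$}.
\end{equation*}
The map $s$ is continuous, $s(y)$ lies over $\xi(y)$, and all values of $s$ lie in one compact set. From \eqref{eq:b} we get the exact identity
\begin{equation}\label{eq:exact}
g_es(y)=s(ey)\,a_{t_n}c_e,\quad\text{for $e\in E_n$}.
\end{equation}

The map $(x,l)\mapsto s(x)l$ is an $L$-equivariant continuous bijection of $X\times L$ onto the part of $G/N$ lying over $\xi(X)$. Suppose that $g_q\xi(x)=\xi(x')$ with $x,x'\in X$ and $q$ closed. By injectivity, $\langle qx\rangle=x'$. Hence $x=py$, $x'=p'y$ and $g_q=g_{p'}g_p^{-1}$ for suitable $p,p',y$. Conversely, for any such $p,p',y$, the element $g_{p'}g_p^{-1}$ belongs to $\Gamma_1$, and \eqref{eq:exact} gives
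\begin{equation*}
g_{p'}g_p^{-1}\,s(py)l=s(p'y)\,c_{p'}c_p^{-1}l .
\end{equation*}
The orbit relation of $\Gamma_1$, restricted to $s(X)L$, is therefore exactly $\sim$.

\emph{Step 4: the conformal measure.} Let $\mu$ be balanced. By \eqref{eq:muw}, $\mu_w(eS)=\chi(c_e)^{-1}\mu_{w'}(S)$ for each edge $e$ from $w$ to $w'$. For $w\in V_n$, define
\begin{equation*}
\nu_w^+=\chi(a_{t_1+\cdots+t_n})\ \xi_*\big(e^{-\psi\circ\bv\circ s}\mu_w\big).
\end{equation*}
Then $\|\nu_w^+\|\leqslant CW_n$, with $C$ independent of $w$. Applying $e^{-\psi\circ\bv}$ to \eqref{eq:exact}, we find
\begin{equation*}
J(g_e,\xi(y))\,e^{-\psi(\bv(s(y)))}=\chi(a_{t_n}c_e)^{-1}e^{-\psi(\bv(s(ey)))},\quad\text{for $e\in E_n$}.
\end{equation*}
Hence, for each edge $e$ from $w$ to $w'$,
\begin{equation}\label{eq:restrict}
g_e\star\nu_{w'}^+=\nu_w^+|_{\xi(eX_{w'})}.
\end{equation}

For a reduced word $q$ from the root to $w$, put $\Omega_q=\{\langle qy\rangle:y\in X_w\}$. Consider the measure $g_q\star\nu_w^+$ on $\xi(\Omega_q)$. These measures agree on overlaps. Indeed, let $\omega\in\Omega_q\cap\Omega_{q'}$. A sufficiently long initial segment $q''$ of $\omega$ equals both $\langle qp\rangle$ and $\langle q'p'\rangle$, for paths $p,p'$ without reversed edges. Then $\omega\in\Omega_{q''}\subset\Omega_q\cap\Omega_{q'}$, and by \eqref{eq:restrict} both measures restrict to the one belonging to $q''$.

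The measures thus glue to a measure $\nu_1$ on $\bigcup_q\xi(\Omega_q)\subset\Lambda_1$. It is fixed by $\Gamma_1$, because $\Gamma_1$ permutes the measures $g_q\star\nu_w^+$.

To see that $\nu_1$ is finite, take $\omega\in\bigcup_q\Omega_q$ outside $X$, and cut it after its last reversed letter $\bar e$, say with $e\in E_n$. This writes $\omega=qy$, where $y\in X_w$, $w\in V_{n-1}$ and $\xi(y)\in Y_{\bar e}$. For fixed $q$, these words carry mass at most $|g_q|_{Y_{\bar e}}CW_{n-1}$. By \eqref{eq:pp} and \eqref{eq:half},
\begin{equation*}
\|\nu_1\|\leqslant C+\sum_{k\geqslant0}2^{-k}\sum_{n\geqslant1}|E_n|\,\varepsilon_n\,CW_{n-1}<\infty .
\end{equation*}

Every vertex can be reached from the root by a path without reversed edges. Hence the translates of $\xi(X)$ under $\Gamma_1$ carry $\nu_1$. On $\xi(X)$, the measure $\nu_1$ is equivalent to $\xi_*\mu$. Both remaining assertions now follow from Step 3.
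\end{proof}

\section{Sparse pairs and minimality}

For a sparse pair $(\Gamma,\Lambda)$, let $O$ be the set of flags opposite to $\Lambda$. It is open and $\Gamma$-invariant.

\begin{lem}\label{lem:O}
The set $O$ is dense in $\F$. Conditions {\rm(S2)} and {\rm(S3)} hold with $B$ replaced by any non-empty compact set $Q\subset O$.
\end{lem}

\begin{proof}
Let $D=\dim\F$. The flags not opposite to $ko^-$ form the set $k(\F\setminus N^-o)$, and $\F\setminus N^-o$ is a finite union of Bruhat cells of dimension less than $D$. Using smooth local sections of $K\to\F$, we can cover $\F\setminus O$ by countably many Lipschitz images of subsets of $\Lambda\times[0,1]^{D-1}$. Since $\mathcal H^1(\Lambda)=0$, these images have volume $0$. Thus $O$ is dense.

For the second assertion, take a sequence of distinct elements $\gamma_i\in\Gamma$. It suffices to find a subsequence along which $\gamma_iQ$ tends to a point of $\Lambda$ and $|\gamma_i|_Q/|\gamma_i|_B$ is bounded. Write $\gamma_i=k_i\exp(v_i)k_i'$, with $v_i$ in the closed positive chamber. We may assume that $k_i\to k$ and $k_i'\to k'$ in $K$.

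Choose an interior point $\xi$ of $B$ which is opposite to both $ko$ and $(k')^{-1}o^-$. Lemma \ref{lem:cartan}, applied near $k'\xi$, gives
\begin{equation}\label{eq:lower}
\max\big(r(v_i),e^{-\psi(v_i)}\big)\leqslant C|\gamma_i|_B
\end{equation}
for large $i$. In particular $r(v_i)\to0$. Hence $\gamma_i\xi\to ko$ and $\gamma_i^{-1}\xi\to(k')^{-1}o^-$, and both limits belong to $\Lambda$ by (S3).

It follows that $Q$ is opposite to $(k')^{-1}o^-$, so $k_i'Q$ eventually stays in a compact subset of $N^-o$. By Lemma \ref{lem:cartan} and \eqref{eq:lower}, $\gamma_iQ\to ko$ and $|\gamma_i|_Q\leqslant C'|\gamma_i|_B$.
\end{proof}

\begin{lem}\label{lem:add}
Let $(\Gamma,\Lambda)$ be sparse, let $\mathcal U\subset G\times G$ be open and non-empty, and let $T,\varepsilon>0$. There is an element $g=\lambda a_t\rho\in\Gamma_0$, with $(\lambda,\rho)\in\mathcal U$ and $t>T$, such that $\Gamma'=\langle\Gamma,g\rangle$ and $\Lambda'=\overline{\Gamma'\Lambda}$ have the following properties:
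\begin{itemize}
\item[(i)] $\Gamma'$ is the free product of $\Gamma$ and the infinite cyclic group $\langle g\rangle$, and $(\Gamma',\Lambda')$ is sparse;
\item[(ii)] $\gamma\Lambda\cap\Lambda=\emptyset$ for all $\gamma\in\Gamma'\setminus\Gamma$;
\item[(iii)] $\sum_q|q|_\Lambda\leqslant1+\varepsilon$, where $q$ runs over a suitable set of representatives of $\Gamma'/\Gamma$.
\end{itemize}
\end{lem}

\begin{proof}
For $\gamma\in\Gamma\setminus\{1\}$, the flags $\xi$ not opposite to $\gamma\xi$ form a real analytic subset of the connected manifold $\F$. By (S1) it is proper, hence nowhere dense. By Baire's theorem and Lemma \ref{lem:O}, we can choose $(\lambda_0,\rho_0)\in\mathcal U$ and $\xi_0\in\F$ with the following property. The flags $\xi_1=\lambda_0o$, $\xi_{-1}=\rho_0^{-1}o^-$ and $\xi_0$ lie in $O$, and $\gamma\xi_i$ is opposite to $\xi_j$ whenever $(\gamma,i)\neq(1,j)$.

Let $Q\subset O$ be a compact neighbourhood of these three flags. By Lemma \ref{lem:O}, $\gamma Q$ is opposite to $Q$ for all but finitely many $\gamma$. So there are closed balls $B_i\subset Q$ about $\xi_i$ such that $\gamma B_i$ is opposite to $B_j$ whenever $(\gamma,i)\neq(1,j)$. For $j=\pm1$, put
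\begin{equation*}
Y_j=\Lambda\cup\bigcup_{(\gamma,i)\neq(1,-j)}\gamma B_i .
\end{equation*}
This set is compact, again by Lemma \ref{lem:O}, and it is opposite to $\xi_{-j}$.

Let $S=\sum_{\gamma\in\Gamma}|\gamma|_Q<\infty$, and fix $\theta\in(0,1)$ with $(1-\theta)^{-1}\leqslant1+\varepsilon$. Lemma \ref{lem:lattice} gives $g$ of the required form with
\begin{equation*}
g^jY_j\subset B_j,\qquad |g^j|_{Y_j}\leqslant\theta/(2S),\quad\text{for $j=\pm1$}.
\end{equation*}

Each element of the abstract free product $\Gamma*\Z$ can be written uniquely as $q\gamma$, where $\gamma\in\Gamma$ and
\begin{equation*}
q=\gamma_1g^{j_1}\cdots\gamma_ng^{j_n},\qquad n\geqslant0,\quad j_k=\pm1,\quad(\gamma_{k+1},j_{k+1})\neq(1,-j_k).
\end{equation*}
We call $n$ the length $\ell(q)$ of $q$, and for $n\geqslant1$ we put $Y_q=Y_{j_n}$. Since $\gamma_{k+1}B_{j_{k+1}}\subset Y_{j_k}$, induction gives
\begin{equation}\label{eq:words}
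qY_q\subset\gamma_1B_{j_1},\qquad\sum_{\ell(q)=n}|q|_{Y_q}\leqslant\theta^n .
\end{equation}

Now $\gamma(\Lambda\cup B_0)\subset Y_q$, and $\gamma_1B_{j_1}$ is opposite to $\Lambda\cup B_0$. This shows that the free product embeds in $G$. It also proves (ii), and (S1) for $\Gamma'$ with the ball $B_0$. The sum in \eqref{eq:words} gives (iii) and (S2). Condition (S3) follows from Lemma \ref{lem:O} and the inequality
\begin{equation*}
\dist(q\gamma\xi,q\Lambda)\leqslant|q|_{Y_q}\dist(\gamma\xi,\Lambda),\quad\text{for $\xi\in B_0$, $\ell(q)\geqslant1$}.
\end{equation*}

It remains to check that $\mathcal H^1(\Lambda')=0$. For $n\geqslant1$, the set
\begin{equation*}
\Delta_n=\bigcup_{\ell(q)<n}q\Lambda\ \cup\bigcup_{\ell(q)=n}qY_q
\end{equation*}
contains $\Gamma'\Lambda$. We claim that it is closed. Given a sequence in $\Delta_n$, pass to a subsequence for which one of two things happens. Either $q$ is constant, and the sequence stays in a compact piece of $\Delta_n$. Or an initial segment $q'$ of length $k<n$ is constant while $\gamma_{k+1}$ leaves all finite sets. In that case the points lie in $q'\gamma_{k+1}Q$, and they accumulate only in $q'\Lambda$. This proves the claim.

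Hence $\Lambda'\subset\Delta_n$, and $\Lambda'\setminus\Gamma'\Lambda$ is covered by sets of total diameter at most $\theta^n\diam\F$, for every $n$. The countable union $\Gamma'\Lambda$ is also $\mathcal H^1$-null.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm:A}}]
Let $(\Gamma_1,\Lambda_1)$ be given by Proposition \ref{prop:embed} for the diagram of Theorem \ref{thm:universal}. Let $(\mathcal U_k)_{k\geqslant1}$ be a countable base of non-empty open sets in $G\times G$, each listed infinitely often. Apply Lemma \ref{lem:add} repeatedly, with $\mathcal U=\mathcal U_k$, $T=k$ and $\varepsilon=2^{-k}$. We obtain elements $g_k=\lambda_ka_{\tau_k}\rho_k$ and sparse pairs $(\Gamma_{k+1},\Lambda_{k+1})$, where $\Gamma_{k+1}=\Gamma_k*\langle g_k\rangle$. The union $\Gamma=\bigcup_{k\geqslant1}\Gamma_k$ is a free subgroup of $\Gamma_0$. We have $\tau_k\to\infty$, and every point of $G\times G$ is a limit point of $(\lambda_k,\rho_k)$.

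The action of $\Gamma$ on $\F$ is minimal. Indeed, given $\xi\in\F$ and $\lambda\in G$, choose $\rho$ with $\rho\xi\in N^-o$. Then $g_k\xi\to\lambda o$ along any subsequence with $(\lambda_k,\rho_k)\to(\lambda,\rho)$.

A similar argument gives Zariski density. Let $\mathfrak h\subset\mathfrak g$ be the Lie algebra of the Zariski closure of $\Gamma$, and let $\beta$ span its top exterior power in $\bigwedge\mathfrak g$. Let $\Pi$ be the spectral projection of the span of $G\beta$ onto the top eigenspace of $a_1$, and choose $\rho$ with $\Pi(\rho\beta)\neq0$. Every $g_k$ preserves the line $\R\beta$. Passing to limits, we get $\lambda\Pi(\rho\beta)\in\R\beta$ for all $\lambda\in G$. Hence $G$ preserves $\R\beta$, and $\mathfrak h$ is an ideal. Since $\Gamma$ is unbounded in every simple factor, $\mathfrak h=\mathfrak g$.

Now let $Z$ be an ergodic $L$-space. Theorem \ref{thm:universal} gives a balanced spreading measure with Mackey range $Z$, and Proposition \ref{prop:embed} turns it into a measure $\nu_1$. Put
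\begin{equation*}
\nu=\sum_{\gamma\in\Gamma/\Gamma_1}\gamma\star\nu_1 .
\end{equation*}
The partial sum over $\Gamma_k/\Gamma_1$ is carried by $\Lambda_k$. Lemma \ref{lem:add}(iii) therefore gives
\begin{equation*}
\|\nu\|\leqslant\|\nu_1\|\prod_{k\geqslant1}(1+2^{-k})<\infty ,
\end{equation*}
and $\nu$ is $\psi$-conformal for $\Gamma$. By Lemma \ref{lem:add}(ii), the sets $\gamma\Lambda_1$, with $\gamma\in\Gamma/\Gamma_1$, are disjoint. Hence we have $L$-equivariant isomorphisms
\begin{equation*}
L^\infty(\Gamma\backslash G,m_\nu)^N\cong L^\infty(G/N,\hat m_\nu)^\Gamma
\cong L^\infty(G/N,\hat m_{\nu_1})^{\Gamma_1}\cong L^\infty(Z).
\end{equation*}
The first identifies both sides with functions on $G$ which are invariant under $\Gamma$ on the left and $N$ on the right. The second is restriction to the part of $G/N$ over $\Lambda_1$. This proves (i). Taking $L$-invariants shows that $\nu$ is $\Gamma$-ergodic.

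Finally, $\overline{\Gamma z}$ contains $zL$ for $\hat m_\nu$-almost every $z$, by Proposition \ref{prop:embed}. It then contains $\Gamma zL$, which is dense in $G/N$ by minimality. Thus $\Gamma gN$ is dense in $G$ for almost every $g$, which is (ii).
\end{proof}

\section{Quasi-invariance groups of ergodic measures}

\begin{proof}[Proof of Theorem {\rm\ref{thm:B}}]
Apply Theorem \ref{thm:A} to $Z=H\backslash L$, with a quasi-invariant probability measure $\zeta$. The isomorphism in (i) is induced by a Borel map $\pi:\Gamma\backslash G\to Z$. Disintegrate along $\pi$:
\begin{equation*}
m_\nu=\int_Zm_z\,d\zeta(z).
\end{equation*}
Since $\pi$ generates the $N$-invariant sets, this is the ergodic decomposition \cite{GrS}. Compact sets have finite $m_\nu$-measure, so almost every $m_z$ is Radon. Thus there is a conull set $Z_0$ such that the $m_z$, with $z\in Z_0$, are mutually singular, non-zero, ergodic $N$-invariant Radon measures for which almost every orbit is dense.

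For each $l\in L$, the measure $m_\nu\cdot l$ is proportional to $m_\nu$. By uniqueness of disintegration, $m_z\cdot l$ is proportional to $m_{zl}$ for almost every $z$. By Fubini's theorem, we can fix $z\in Z_0$ for which this holds for almost every $l$.

Let $h\in L$. For almost every $l$, both $zl$ and $zhl$ lie in $Z_0$, and the measures $m_z\cdot l$ and $m_z\cdot hl$ are proportional to $m_{zl}$ and $m_{zhl}$ respectively. It follows that $m_z\cdot h$ is proportional to $m_z$ if and only if $zh=z$. Hence $H_{m_z}$ is the stabilizer of $z$. If $l_0$ carries $z$ to the coset $H$, then $m=m_z\cdot l_0$ has $H_m=H$. Almost every $N$-orbit is still dense, since $l_0$ normalizes $N$.
\end{proof}

\begin{proof}[Proof of Corollary {\rm\ref{cor:C}}]
Take $G=\operatorname{PSL}_2(\R)$ and $\psi(v_0)=\delta$, and let $\Gamma_0$ be the fundamental group of the given surface. Let $\Sigma=\Gamma\backslash\mathbb H^2$, with $\Gamma$ as constructed in \S4. The surface is of the first kind because $\Gamma$ acts minimally on the circle. The group $L=A$ acts on $T^1\Sigma=\Gamma\backslash G$ as the geodesic flow, so (i) is Theorem \ref{thm:B} with $H=\{a_t:t\in\tau\Z\}$.

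Let $P$ be the Poisson kernel. For $\delta\geqslant\frac12$, the map $\nu\mapsto\int P(\cdot,\xi)^\delta\,d\nu(\xi)$ is an additive bijection from the non-zero finite measures on the circle onto the positive eigenfunctions on $\mathbb H^2$ with eigenvalue $\delta(\delta-1)$ \cite{Kar}. It takes the conformal measures onto the $\Gamma$-invariant eigenfunctions, and \eqref{eq:BR} is Babillot's measure for the image of $\nu$. An ergodic conformal measure spans an extremal ray, so its eigenfunction is minimal. Part (ii) now follows from Theorem \ref{thm:A}.
\end{proof}

\end{document}
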